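\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{microtype}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\Lg}{\lvert\log\lambda\rvert}
\DeclareMathOperator{\Impt}{Im}
\DeclareMathOperator{\Rept}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[A short proof of quantum diffusion]{Characteristics and a short proof of quantum diffusion for the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Black, Drogin and Hern\'andez on time-averaged quantum diffusion for the Anderson model on $\Z^d$, $d\geq2$, with Gaussian disorder of small strength $\lambda$. One argument covers all dimensions and reaches the time $\lambda^{-5/2+\delta}$, which they obtained for $d\geq12$. Their scaling limit for the resolvent and their delocalization bound for eigenfunctions follow with the same improvement. The disorder is turned on gradually while the spectral parameter moves along a characteristic. Each Fourier mode of the expected squared resolvent then solves a scalar Riccati equation up to a small error. The only probabilistic inequalities imported are the Gaussian Poincar\'e inequality and the tail bound for a Gaussian series of matrices.
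\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the random operator
\begin{equation}\label{eq:H}
H=\Delta+\lambda V\quad\text{on }\ell^2(\Z^d),\qquad d\geq2.
\end{equation}
Here $\Delta f(x)=\sum_{|y-x|=1}f(y)$, the values $V_x$ of the potential are independent standard Gaussians, and $0<\lambda<1$.

Anderson~\cite{And58} proposed such operators as models for an electron in an impure crystal. Localization at strong disorder is well understood~\cite{AW15}. At weak disorder one expects a particle to fly freely for a time of order $\lambda^{-2}$, scatter, and start afresh. Its displacement at time $T$ should therefore be of order
\[
\ell_T:=\min\{T,\lambda^{-1}\sqrt T\}.
\]
Black, Drogin and Hern\'andez~\cite{BDH25b} confirmed this beyond the scattering time for the time-averaged distribution
\[
\mu_T(x):=\frac1T\int_0^T|(e^{-itH})_{0x}|^2\diff t .
\]
They reach $T=\lambda^{-2-\kappa_d+\delta}$, where $\kappa_d=\frac2{13}$ for $d\in\{2,4,5,6\}$, $\kappa_3=\frac29$, $\kappa_d=\frac{2d-12}{3d-12}$ for $7\leq d\leq12$, and $\kappa_d=\frac12$ for $d\geq12$. We give a simpler proof, which also allows every $\kappa_d$ to be replaced by $\frac12$.

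\begin{theorem}[Dynamical delocalization]\label{thm:dyn}
Let $d\geq2$ and $\delta,A>0$. There are $c,C>0$, depending only on $d,\delta,A$, with the following property. With probability at least $1-C\lambda^A$, for all $C\leq T\leq\lambda^{-5/2+\delta}$,
\begin{equation}\label{eq:lower}
\sum_{x\in\Z^d}|x|^2\mu_T(x)\geq c\,\ell_T^2
\end{equation}
and
\begin{equation}\label{eq:tail}
\sum_{|x|\geq C\ell_T}\mu_T(x)\leq\delta .
\end{equation}
\end{theorem}

This contains~\cite[Theorem 1.1]{BDH25b}, with one necessary correction. That statement has $c\lambda^{-2}T$ on the right of~\eqref{eq:lower} for all $T\geq C$. This cannot hold when $T\ll\lambda^{-2}$, because the left side is $O(T^2)$ for every potential. The theorem is accordingly quoted with the condition $T\geq\lambda^{-2}$ in~\cite{Her25,AHLT26}, and then $\ell_T^2=\lambda^{-2}T$. For smaller $T$, \eqref{eq:lower} gives the correct ballistic order.

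The two other theorems of~\cite{BDH25b} come out of the same resolvent estimate. As in that paper, we avoid the energies
\[
\Sigma_d:=(\R\setminus[-2d,2d])\cup(2d+4\Z)\cup\{0\}.
\]
Let $\Gamma$ be the fundamental solution of $-\Delta_{\R^d}$, that is, $c_d|y|^{2-d}$ for $d\geq3$ and $-\frac1{2\pi}\log|y|$ for $d=2$. The positive functions $\rho$ and $\nu$ are defined in Section~\ref{sec:prelim}.

\begin{theorem}[Scaling limit of the resolvent]\label{thm:scaling}
Let $E\notin\Sigma_d$, $0<\kappa<\frac12$ and $\max\{0,2\kappa-\frac12\}<\kappa'<\kappa$, and put $\ell=\lambda^{-2-\kappa'/2}$. Let $f\in C_c^\infty(\R^d)$, with $\int f=0$ if $d=2$. Then almost surely
\[
\lim_{\lambda\to0}\lambda^{-2}\ell^{-2}\sum_{x\in\Z^d}f(x/\ell)\,\big|(H-E-i\lambda^{2+\kappa})^{-1}_{0x}\big|^2
=\beta_E\int f(y)\Gamma(y)\diff y,
\]
where $\beta_E=4d\pi^2\rho(E)^3/\nu(E)$.
\end{theorem}

For the last result, let $H_L$ be the operator~\eqref{eq:H} on the torus $\Z^d_L=\Z^d/L\Z^d$, where $L=\lceil\lambda^{-100}\rceil$. Call a unit vector $\psi$ \emph{$\varrho$-localized} if the sum of $|\psi(x)|^2$ over some ball of radius $\varrho$ is at least $\frac9{10}$.

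\begin{theorem}[Delocalization of most eigenfunctions]\label{thm:deloc}
Let $I\subset\R\setminus\Sigma_d$ be a compact interval of positive length, $0<\delta<\frac14$ and $A>0$. With probability at least $1-C\lambda^A$, at most a fraction $C\lambda^{\delta/2}$ of the vectors in an orthonormal eigenbasis of $H_L$ with eigenvalue in $I$ are $\lambda^{-9/4+\delta}$-localized. Here $C=C(d,I,\delta,A)$.
\end{theorem}

The rigorous theory of transport at weak disorder started from perturbative expansions of the propagator. Spohn~\cite{Spo77} and Erd\H{o}s and Yau~\cite{EY00} treated times of order $\lambda^{-2}$. Erd\H{o}s, Salmhofer and Yau~\cite{ESY07} derived the heat equation, in expectation and for $d\geq3$, at slightly longer times. Their result needs no time average and is not implied by ours. Lower bounds of order about $\lambda^{-2}$ on the localization length are due to Schlag, Shubin and Wolff~\cite{SSW02} and to Chen~\cite{Che05}.

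The paper~\cite{BDH25b} replaced these expansions by self-consistent equations, in particular the $T$-equation of~\cite{EKYY13}. Hern\'andez's lecture notes~\cite{Her25} give the simplest account of that method known to us. They prove a lower bound on the displacement up to time $\lambda^{-2-\kappa}$ for $\kappa<\frac1{10}$. Fu~\cite{Fu26} has extended the method to block potentials. In a different direction, absolutely continuous spectrum for $d\geq3$ and uniformly distributed potentials has been announced in~\cite{Ope26}. We use no theorem from any of these papers.

\subsection{Outline of the argument}
For a resolvent $R$ at $z=E+i\eta$, we study the Fourier transform
\[
Z(\xi)=\sum_xe^{i\xi\cdot x}|R_{0x}|^2 .
\]
In this outline $\eta\leq\lambda^2$ and logarithms are ignored.

\subsubsection{Step 1: Concentration}
Slightly above the height $\lambda^2$, the potential is small once it is placed between two square roots of the free resolvent. A Neumann series and the resolvent identity then give $\ell^4$ bounds on $R$. By the Poincar\'e inequality, $R_{00}$ and $\eta Z(\xi)$ fluctuate by at most $\Lambda(\eta)\approx\lambda^{5/2}/\eta$.

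\subsubsection{Step 2: The characteristic}
Replace $\lambda V$ by $\sqrt s\,V$ with $0\leq s\leq\lambda^2$. Let the spectral parameter move according to $\dot z_s=-\E R_{00}$, arriving at $z$ when $s=\lambda^2$. Along this curve the derivative of $\E R_{00}$ is a covariance, which is small by Step 1. So $\E R_{00}$ stays close to its value at $s=0$, where there is no potential.

\subsubsection{Step 3: The Riccati equation}
Along the same curve, $\phi=\E Z(\xi)$ satisfies $\dot\phi\approx\phi^2$. We compare $\phi$ with the explicit solution. Write $\eta_s=\Impt z_s$. A relative error made at height $\eta_s$ has size $\Lambda(\eta_s)$, and it is later amplified by at most $\eta_s/\eta$. The product is $\Lambda(\eta)$ at every height. Hence the profile is accurate in the whole range where Step 1 gives concentration.

\subsection{Comparison to earlier proofs}
The principle behind Step 1 is due to~\cite{BDH25b}: $\ell^4$ bounds on the resolvent control its fluctuations, and they can be inherited from restriction estimates for $\Delta$. The noncommutative Khintchine inequality was applied to this model in~\cite{BDH25a}. The smallness of the sandwiched potential is mentioned in the introduction of~\cite{BDH25b}, with reference to~\cite{Bou02,SSW02,BDH25a}. We also follow~\cite{BDH25b} in computing the moments of the free kernel and in passing from energy to time by Plancherel's theorem.

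The method of characteristics comes from random matrix theory; see Pastur~\cite{Pas72} and von Soosten and Warzel~\cite{vSW19}. For band matrices, a matrix-valued stochastic form of our Riccati equation was derived by Dubova and Yang~\cite{DY24}, and the method was taken much further in~\cite{YY25,ER25}. Our contribution is to observe that for~\eqref{eq:H} the flow can be run on expectations alone. It then reduces to two scalar equations, which close using only variance bounds.

This removes most of the proof in~\cite{BDH25b}.
\begin{itemize}
\item A Neumann series replaces the Dyson series estimates of~\cite{BDH25a} and the comparison of the spectral projections of $H$ and $\Delta$.
\item One elementary $\ell^6$ bound, proved below, serves in every dimension. Neither the sharp Fourier decay of the level surfaces in $d=3$ nor lattice Strichartz estimates are needed.
\item Two scalar differential equations replace the fixed point equation and its stability, the entrywise local law, the extra iteration for $d\geq7$, the inversion of the $T$-equation, and the comparison with an elliptic equation on $\R^d$.
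\end{itemize}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and states the two inequalities we import. Section~\ref{sec:apriori} proves the $\ell^4$ bounds. Section~\ref{sec:char} deduces concentration and carries out Step 2, and Section~\ref{sec:profile} carries out Step 3. The three theorems are proved in Section~\ref{sec:proofs}. A computation for the free resolvent is left to the appendix.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Constants}
We fix $0<\delta<\frac14$, which is no loss in Theorem~\ref{thm:dyn}. We also fix compact sets $I,I'\subset\R\setminus\Sigma_d$ with $I$ in the interior of $I'$. The constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on $d,\delta,I,I'$ and on a moment exponent $p\geq2$. We always take $\lambda$ small in terms of these parameters; for other $\lambda$, Theorems~\ref{thm:dyn} and~\ref{thm:deloc} hold by enlarging $C$.

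An event holds \emph{with high probability} if its complement has probability $O_A(\lambda^A)$ for every $A$. We write $\|\cdot\|_q$ for $\ell^q$ norms, $\|\cdot\|$ for the operator norm on $\ell^2$, and $\|X\|_{L^p}=(\E|X|^p)^{1/p}$. Our error parameter and length scale are
\[
\Lambda(\eta):=\lambda^{1/2}\Lg^4\Big(1+\frac{\lambda^2}{\eta}\Big),\qquad
r(\eta):=\big(\eta(\eta+\lambda^2)\big)^{-1/2}.
\]
Note that $\Lambda(\eta)\leq2\lambda^\delta\Lg^4$ when $\eta\geq\lambda^{5/2-\delta}$.

\subsection{The Laplacian and resolvents}
The operator $\Delta$ is the Fourier multiplier with symbol $\omega(\xi)=2\sum_j\cos\xi_j$ on $\T^d=\R^d/2\pi\Z^d$. The critical values of $\omega$ lie in $\Sigma_d$. Let $\rho(t)\diff t$ and $\nu(t)\diff t$ be the images under $\omega$ of the measures $(2\pi)^{-d}\diff\xi$ and $(2\pi)^{-d}|\nabla\omega|^2\diff\xi$. By the coarea formula, $\rho$ and $\nu$ are continuous and positive on $\R\setminus\Sigma_d$, and $\rho$ has integral $1$ over this set.

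Let $R=(\Delta+v-z)^{-1}$, on $\Z^d$ or on $\Z^d_L$, where $v$ is a real potential and $z=E+i\eta$ with $\eta>0$. The matrix $R$ is symmetric, so $R^*=\overline R$. It satisfies $\|R\|\leq\eta^{-1}$ and the Ward identity
\begin{equation}\label{eq:ward}
\|R\delta_x\|_2^2=\|R^*\delta_x\|_2^2=\eta^{-1}\Impt R_{xx}.
\end{equation}
If $P_x$ is the projection onto $\delta_x$, then $\partial_{v_x}R=-RP_xR$ and $\partial_zR=R^2$. Let $U$ be multiplication by $e^{i\xi\cdot x}$, and set
\[
Z_x(\xi):=(RUR^*U^*)_{xx}=\sum_ye^{i\xi\cdot(y-x)}|R_{xy}|^2,\qquad Z:=Z_0 .
\]
On the torus it is understood that $\xi\in\frac{2\pi}L\Z^d$.

For the free resolvent on $\Z^d$ at a point $w$ with $\Impt w>0$, define
\begin{gather*}
m(w):=(\Delta-w)^{-1}_{00},\qquad K_w(x):=\frac{\Impt w}{\Impt m(w)}\,\big|(\Delta-w)^{-1}_{0x}\big|^2,\\
Y_w(\xi):=\sum_x(1-\cos\xi\cdot x)K_w(x).
\end{gather*}
By~\eqref{eq:ward}, $K_w$ is a probability distribution, so $0\leq Y_w\leq2$. The facts we need about $m$ and $Y_w$ are in Lemma~\ref{lem:free}.

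\subsection{Passing to the torus}
Identify $\Z^d_L$ with $\Z^d\cap(-L/2,L/2]^d$, and write $\Delta_L$ for its Laplacian.

\begin{lemma}\label{lem:torus}
Let $v:\Z^d\to\R$ and $\eta\geq\lambda^3$. Let $R,Z$ be defined on $\Z^d$, and let $R^L,Z^L$ be defined on $\Z^d_L$ using the restriction of $v$. If $\xi\in\R^d$ and $\xi_L$ is a nearest point of $\frac{2\pi}L\Z^d$, then
\[
|R_{00}-R^L_{00}|+|Z(\xi)-Z^L(\xi_L)|\lesssim\lambda^{90}.
\]
\end{lemma}

\begin{proof}
Let $u=R\delta_0$, and let $\varphi$ be a bounded function with Lipschitz constant $a$. Then
\begin{equation}\label{eq:comm}
(\Delta+v-z)(\varphi u)=\varphi(0)\delta_0+[\Delta,\varphi]u,\qquad\|[\Delta,\varphi]u\|_2\leq2da\eta^{-1}.
\end{equation}
Hence $\|\varphi u-\varphi(0)u\|_2\leq2da\eta^{-2}$. Taking $\varphi=\min\{|x|,n\}$ and letting $n\to\infty$ gives $\||x|u\|_2\lesssim\eta^{-2}$. Therefore $|Z(\xi)-Z(\xi_L)|\lesssim\eta^{-3}/L$.

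For $\varphi=(1-4|x|/L)_+$, the identity~\eqref{eq:comm} also holds with $\Delta_L$ on the left. So $\varphi u$ is within $O(\eta^{-2}/L)$ in $\ell^2$ of both $u$ and $R^L\delta_0$. These two vectors have norm at most $\eta^{-1}$, and the lemma follows.
\end{proof}

\subsection{Two Gaussian inequalities}
Let $g=(g_j)$ be a finite family of independent standard Gaussians. The Poincar\'e inequality in $L^p$~\cite[Theorem 2.2]{Pis86} states that every complex $C^1$ function $F$ with bounded gradient satisfies
\begin{equation}\label{eq:poincare}
\|F(g)-\E F(g)\|_{L^p}\leq C_p\big\||\nabla F(g)|\big\|_{L^p},
\end{equation}
where $C_p$ depends only on $p$. The tail form of the noncommutative Khintchine inequality~\cite[Theorem 4.1]{Tro12} states that for deterministic Hermitian $n\times n$ matrices $X_j$ and $t>0$,
\begin{equation}\label{eq:nck}
\mathbb P\Big(\Big\|\sum_jg_jX_j\Big\|\geq t\Big)\leq2n\exp\Big(-\frac{t^2}{2\|\sum_jX_j^2\|}\Big).
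\end{equation}

\section{A priori \texorpdfstring{$\ell^4$}{l4} estimates for the resolvent}\label{sec:apriori}

In Sections~\ref{sec:apriori}--\ref{sec:profile} we work on the torus unless stated otherwise, with
\[
R=R_s(z):=(\Delta_L+\sqrt s\,V-z)^{-1},\qquad0\leq s\leq\lambda^2 .
\]
The goal of this section is the following bound.

\begin{proposition}\label{prp:apriori}
Fix $s\in[0,\lambda^2]$, $E\in I'$ and $\lambda^3\leq\eta\leq2$, and put $\gamma=\eta+\lambda^2\Lg^3$. Outside an event of probability at most $e^{-c\Lg^2}$,
\[
\|R\|_{2\to4}^2\lesssim\gamma^{3/4}\eta^{-2},\qquad
\|R\delta_0\|_4^2\lesssim\gamma^{3/4}\eta^{-1}\big(\Lg+\Impt R_{00}\big).
\]
\end{proposition}

Its deterministic ingredient is a bound of Tomas--Stein type~\cite{Tom75}.

\begin{lemma}\label{lem:six}
For $E\in I'$ and $\alpha\geq1/L$ we have $\|\One_{[E-\alpha,E+\alpha]}(\Delta_L)\|_{2\to6}\lesssim\alpha^{1/2}$.
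\end{lemma}

\subsection{The Neumann series}
\begin{proof}[Proof of Proposition~\ref{prp:apriori} using Lemma~\ref{lem:six}]
Let $B=|\Delta_L-E-i\gamma|$, so that $B\geq\gamma$. For $k\geq0$ let $\Pi_k$ be the spectral projection of $B$ onto $[2^k\gamma,2^{k+1}\gamma)$. Only $O(\Lg)$ of these are nonzero. Lemma~\ref{lem:six} gives $\|\Pi_k\|_{2\to\infty}\lesssim(2^k\gamma)^{1/2}$. Since $\|f\|_4\leq\|f\|_2^{1/4}\|f\|_6^{3/4}$, it also gives $\|\Pi_k\|_{2\to4}\lesssim(2^k\gamma)^{3/8}$. Summing over $k$,
\begin{equation}\label{eq:B}
\|B^{-1/2}\|_{2\to4}\lesssim\gamma^{-1/8},\qquad\|B^{-1/2}\delta_0\|_2^2=(B^{-1})_{00}\lesssim\Lg .
\end{equation}

Write $B^{-1/2}VB^{-1/2}=\sum_xV_xX_x$ with $X_x=B^{-1/2}P_xB^{-1/2}$. By translation invariance $\sum_xX_x^2=(B^{-1})_{00}B^{-1}$, which has norm $O(\lambda^{-2}\Lg^{-2})$. By~\eqref{eq:nck},
\[
\lambda\|B^{-1/2}VB^{-1/2}\|\leq\tfrac12
\]
outside an event of probability $2L^de^{-c\Lg^2}$. The factor $2L^d$ is absorbed by decreasing $c$.

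The operator $B^{-1/2}(\Delta_L-E-i\gamma)B^{-1/2}$ is unitary. On the good event, a Neumann series therefore gives $R_s(E+i\gamma)=B^{-1/2}WB^{-1/2}$ with $\|W\|\leq2$. The resolvent identity $R=R_s(E+i\gamma)\big(1-i(\gamma-\eta)R\big)$ and~\eqref{eq:B} now show that, for every $f$,
\[
\|Rf\|_4^2\lesssim\gamma^{-1/4}\big(\|B^{-1/2}f\|_2^2+\gamma\|Rf\|_2^2\big).
\]
The first claim follows from $B\geq\gamma\geq\eta$ and $\|R\|\leq\eta^{-1}$. For the second, take $f=\delta_0$ and use~\eqref{eq:B} and~\eqref{eq:ward}.
\end{proof}

\subsection{Spectral projections of the Laplacian}
We use the classical device of writing an even power as a convolution; see for instance~\cite{Fos07}. It needs only one curved direction on the level sets of $\omega$.

\begin{proof}[Proof of Lemma~\ref{lem:six}]
It suffices to prove the bound on $\Z^d$, for all $\alpha>0$. Indeed, choose a Schwartz function $\chi$ with compactly supported Fourier transform and $|\chi|\geq1$ on $[0,1]^d$. Regard $f$ in the range of the projection as a periodic function on $\Z^d$, and put $\tilde f=\chi(\cdot/L)f$. Then $\|f\|_6\leq\|\tilde f\|_6$ and $\|\tilde f\|_2\lesssim\|f\|_2$, and $\tilde f$ has Fourier support in $\{|\omega-E|\leq\alpha+C/L\}$.

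\emph{A curved direction.} Suppose $\omega(\xi)\notin\Sigma_d$, and write $c_j=\cos\xi_j$. We claim that there are $i\neq j$ with $|c_j|<1$ and $c_i+c_j\neq0$. Since $\xi$ is not a critical point, $|c_j|<1$ for some $j$. If no $i$ works for this $j$, then $c_i=-c_j$ for all $i\neq j$, and so $0\neq\omega(\xi)=2(2-d)c_j$. Thus $d\geq3$ and $c_j\neq0$, and any two indices other than $j$ will do.

Relabel the coordinates so that $(i,j)=(1,d)$, and write $\xi=(\xi',\xi_d)$. Near our point, the level sets of $\omega$ are graphs $\xi_d=h(\xi')$ that depend smoothly on the level. Implicit differentiation gives
\[
\partial_1^2h=-\frac{(c_1+c_d)(1-c_1c_d)}{\sin^3\xi_d}\neq0 .
\]
Hence the point is the center of a closed cube $Q=Q'\times Q_d$, of side at most $1$, with the following property. If $S=Q\cap\{|\omega-E|\leq\alpha\}$ is nonempty and $h$ describes the level set through one of its points, then
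\begin{equation}\label{eq:graph}
|\xi_d-h(\xi')|\lesssim\alpha\ \text{ on }S,\qquad|\partial_1^2h|\geq c\ \text{ on }Q'.
\end{equation}
The interiors of finitely many such cubes cover $\omega^{-1}(I')$. They therefore cover $\{|\omega-E|\leq\alpha\}$ for all $E\in I'$ and $\alpha\leq c$. For $\alpha>c$ the lemma follows from $\|f\|_6\leq\|f\|_2$. So we may assume that $\hat f$ is supported in one set $S$ as above.

\emph{The convolution bound.} By Plancherel and Cauchy--Schwarz,
\[
\|f\|_6^6\lesssim\|\hat f*\hat f*\hat f\|_{L^2(\T^d)}^2\lesssim\|\One_S*\One_S*\One_S\|_\infty\|f\|_2^6 .
\]
We must show that, for each $k$, the set of $(\xi,\zeta)$ with $\xi,\zeta,k-\xi-\zeta\in S$ has measure $O(\alpha^3)$. Since $Q+Q+Q$ has side less than $2\pi$, we may compute in $\R^d$. By~\eqref{eq:graph}, the integrals over $\xi_d$ and $\zeta_d$ contribute $O(\alpha^2)$, and the other variables must satisfy
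\[
|\Phi-k_d|\leq C\alpha,\qquad\Phi:=h(\xi')+h(\zeta')+h(k'-\xi'-\zeta').
\]
Freeze all of them except $(\xi_1,\zeta_1)$. Then $\Phi$ is a function on a compact convex subset of the plane. After a change of sign if necessary, its Hessian is at least $c$ times the identity. In polar coordinates centered at its minimum point, with radius $t$, we have $\partial_t\Phi\geq ct$. So on each ray, the set where $\Phi$ lies in a given interval of length $2C\alpha$ has $t\diff t$-measure $O(\alpha)$. Integrating over the angle gives the last factor of $\alpha$.
\end{proof}

\section{The characteristic flow: proof of the local law}\label{sec:char}

Fix $z=E+i\eta$ with
\begin{equation}\label{eq:domain}
E\in I,\qquad\lambda^{5/2-\delta}\leq\eta\leq1 .
\end{equation}
The \emph{characteristic} ending at $z$ is the deterministic curve defined by
\begin{equation}\label{eq:char}
\dot z_s=-\theta_s,\qquad\theta_s:=\E R_s(z_s)_{00},\qquad z_{\lambda^2}=z .
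\end{equation}
We write $\eta_s=\Impt z_s$, and we denote its starting point by $w:=z_0$.

\begin{theorem}[Local law]\label{thm:local}
The characteristic exists on $[0,\lambda^2]$ and depends continuously on $z$. For all $s$ it satisfies $\eta\leq\eta_s\leq2$, $|z_s-z|\leq2\lambda\Lg^{1/2}$, and
\begin{equation}\label{eq:local}
|\theta_s-m(w)|\lesssim\Lambda(\eta)\Lg .
\end{equation}
In particular $\Impt\theta_s\asymp1$, and
\begin{equation}\label{eq:Imw}
\Impt w=\eta+\lambda^2\big(\Impt m(w)+O(\Lambda(\eta)\Lg)\big)\asymp\eta+\lambda^2 .
\end{equation}
\end{theorem}

\subsection{Concentration and the evolution identities}
The proof uses two lemmas, which we state so that they also serve in the next section.

\begin{lemma}\label{lem:conc}
Let $R=R_s(E+i\eta)$ with $s\in[0,\lambda^2]$, $E\in I'$ and $\lambda^{5/2-\delta}\leq\eta\leq2$, and let $\theta=\E R_{00}$. Then
\[
\|R_{00}-\theta\|_{L^p}+\eta\|Z(\xi)-\E Z(\xi)\|_{L^p}\lesssim\Lambda(\eta)(1+\Impt\theta).
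\]
\end{lemma}

\begin{proof}
Put $u=R\delta_0$. Then
\[
\partial_{V_x}R_{00}=-\sqrt s\,u(x)^2,\qquad
\partial_{V_x}Z=-\sqrt s\,\big[u(x)(RU\bar u)(x)+\bar u(x)(R^*Uu)(x)\big].
\]
By H\"older's inequality and $R^*=\overline R$,
\begin{align*}
|\nabla R_{00}|+\eta|\nabla Z|
&\leq\lambda\|u\|_4^2+2\lambda\eta\|u\|_4\|R\|_{2\to4}\|u\|_2\\
&\leq2\lambda\|u\|_4^2+\lambda\eta^2\|R\|_{2\to4}^2\|u\|_2^2 .
\end{align*}
On the good event of Proposition~\ref{prp:apriori}, \eqref{eq:ward} bounds this by
\[
C\lambda\gamma^{3/4}\eta^{-1}(\Lg+\Impt R_{00})\lesssim\Lambda(\eta)(1+\Impt R_{00}).
\]
Here we used $\gamma^{-1/4}\leq\lambda^{-1/2}$ and $\gamma/\eta\leq\Lg^3(1+\lambda^2/\eta)$. On the exceptional event the same expression is at most $3\eta^{-2}$, which contributes $O(\lambda)$ in $L^p$. By~\eqref{eq:poincare}, the left side of the lemma is therefore at most
\[
C\Lambda(\eta)\big(1+\Impt\theta+\|R_{00}-\theta\|_{L^p}\big).
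\]
Since $C\Lambda(\eta)\leq\frac12$, the last term can be absorbed.
\end{proof}

\begin{lemma}\label{lem:evol}
Along a solution of~\eqref{eq:char}, let $R=R_s(z_s)$ and $\phi_s(\xi)=\E Z(\xi)$, and put $\mathfrak e_s=\E\big[|R_{00}-\theta_s|\Impt R_{00}\big]$. Then $\phi_s$ is real, and
\[
|\dot\theta_s|\leq\eta_s^{-1}\mathfrak e_s,\qquad
|\dot\phi_s-\phi_s^2|\leq\Var Z(\xi)+2\eta_s^{-2}\mathfrak e_s .
\]
\end{lemma}

\begin{proof}
If $F$ is smooth with bounded derivatives, Gaussian integration by parts gives $\frac{\diff}{\diff s}\E F(\sqrt sV)=\frac12\sum_x\E(\partial_{v_x}^2F)(\sqrt sV)$. For the resolvent,
\[
\frac12\sum_x\partial_{v_x}^2R+\dot z_s\,\partial_zR=RDR,\qquad D:=\sum_x(R_{xx}-\theta_s)P_x .
\]
Write $\langle X\rangle=L^{-d}\,\E\tr X$. By translation invariance, $\theta_s=\langle R\rangle$ and $\phi_s=\langle RUR^*U^*\rangle$. The latter is real because $|R_{xy}|=|R_{yx}|$. First,
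\[
\dot\theta_s=\langle RDR\rangle=\E\big[(R_{00}-\theta_s)(R^2)_{00}\big],
\]
and $|(R^2)_{00}|\leq\eta_s^{-1}\Impt R_{00}$ by~\eqref{eq:ward}. Second, the product rule and cyclicity of the trace give
\[
\dot\phi_s=\sum_x\langle RP_xRUR^*P_xR^*U^*\rangle+\langle DRUR^*U^*R\rangle+\langle D^*R^*U^*RUR^*\rangle .
\]
The sum equals
\[
L^{-d}\sum_x\E\big[(RUR^*)_{xx}(R^*U^*R)_{xx}\big]=\E|Z(\xi)|^2=\phi_s^2+\Var Z(\xi).
\]
In the other two terms, apply~\eqref{eq:ward} to the outer resolvents and bound the middle one by $\eta_s^{-1}$. This shows that the $(x,x)$ entries of $RUR^*U^*R$ and $R^*U^*RUR^*$ have modulus at most $\eta_s^{-2}\Impt R_{xx}$. So each term has modulus at most $\eta_s^{-2}\mathfrak e_s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
The vector field in~\eqref{eq:char} is $C^1$, and $0<\Impt\theta_s\leq|\theta_s|\leq\eta_s^{-1}$. As $s$ decreases from $\lambda^2$, the height $\eta_s$ increases and the speed stays below $\eta^{-1}$. So the solution exists down to $s=0$ and is continuous in $z$. Moreover $\frac{\diff}{\diff s}\eta_s^2\geq-2$, so $\eta_s^2\leq\eta^2+2\lambda^2\leq4$. Set
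\begin{equation}\label{eq:n}
n_s:=\phi_s(0)=\frac{\Impt\theta_s}{\eta_s}=-\frac{\dot\eta_s}{\eta_s},\qquad\text{so that}\quad
\int_0^{\lambda^2}n_s\diff s=\log\frac{\eta_0}{\eta}\leq3\Lg .
\end{equation}
Since $|\theta_s|^2\leq\E\|R\delta_0\|_2^2=n_s$, Cauchy--Schwarz gives $|z_s-z|\leq2\lambda\Lg^{1/2}$. Thus $\Rept z_s\in I'$, and Lemma~\ref{lem:conc} applies along the whole curve.

By Lemmas~\ref{lem:torus} and~\ref{lem:free}, $\theta_0=m(w)+O(\lambda^{90})$ and $\Impt m(w)\asymp1$. Let $[0,s_*]$ be the largest initial interval on which $|\theta_s-m(w)|\leq\frac12\Impt m(w)$. On it $\Impt\theta_s\asymp1$, so Lemma~\ref{lem:conc} with $p=2$ gives
\begin{equation}\label{eq:errors}
\mathfrak e_s\lesssim\Lambda(\eta_s),\qquad\Var Z(\xi)\lesssim\eta_s^{-2}\Lambda(\eta_s)^2,\qquad\eta_s^{-1}\asymp n_s .
\end{equation}
Lemma~\ref{lem:evol} then gives $|\dot\theta_s|\lesssim\Lambda(\eta)n_s$. Integrating with~\eqref{eq:n} proves~\eqref{eq:local} on $[0,s_*]$. The right side of~\eqref{eq:local} tends to zero with $\lambda$, so $s_*=\lambda^2$. Finally, \eqref{eq:Imw} follows by integrating~\eqref{eq:char}.\qed

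\section{The diffusion profile}\label{sec:profile}

For $z$ as in~\eqref{eq:domain}, let $w$ be the starting point of its characteristic, and define
\begin{equation}\label{eq:Psi}
\Psi(\xi):=\frac{1-Y_w(\xi)}{1+(N-1)Y_w(\xi)},\qquad N:=\frac{\Impt w}{\eta}\geq1 .
\end{equation}
This is the characteristic function of a random walk with step distribution $K_w$, stopped after a geometric number of steps with mean $N$. In particular $|\Psi|\leq1$ and $\Psi(0)=1$. The three theorems of the introduction all rest on the next estimate.

\begin{theorem}\label{thm:profile}
Let $z$ satisfy~\eqref{eq:domain}. Let $Z$ be formed either from $(H_L-z)^{-1}$ with $\xi\in\frac{2\pi}L\Z^d$, or from $(H-z)^{-1}$ with $\xi\in\R^d$. Then
\[
\big\|\eta Z(\xi)-\Impt m(w)\,\Psi(\xi)\big\|_{L^p}\lesssim\Lambda(\eta)\Lg .
\]
\end{theorem}

\subsection{Solving the Riccati equation}
\begin{proof}[Proof of Theorem~\ref{thm:profile}]
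Fix $\xi\in\R^d$ and write $Y=Y_w(\xi)$. By Lemma~\ref{lem:torus}, it is enough to prove the estimate with $Z(\xi)$ replaced by the torus quantity at $\xi_L$. Lemma~\ref{lem:evol} and~\eqref{eq:errors} show that at every frequency
\[
\dot\phi_s=\phi_s^2+O\big(\Lambda(\eta_s)n_s^2\big).
\]
We use this at $\xi_L$ and at $0$, where $\phi_s(0)=n_s$. Since $|\phi_s|\leq n_s$, the quantity $q_s:=1-\phi_s(\xi_L)/n_s$ lies in $[0,2]$. It obeys the logistic equation
\[
\dot q_s=n_sq_s(1-q_s)+O\big(\Lambda(\eta_s)n_s\big).
\]
Lemma~\ref{lem:torus} with $v=0$, together with $n_0\gtrsim1$, gives $q_0=Y+O(\lambda^{90})$.

Put $N_s=\eta_0/\eta_s\geq1$. Since $\dot N_s=n_sN_s$, the function
\[
\tilde q_s:=\frac{N_sY}{1+(N_s-1)Y}\geq0
\]
solves the logistic equation with no error term. It starts at $Y$ and ends at $1-\Psi(\xi)$. Because $\dot\eta_s=-n_s\eta_s$, the weighted difference $e_s:=\eta_s(q_s-\tilde q_s)$ satisfies
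\[
\dot e_s=-n_s(q_s+\tilde q_s)e_s+O\big(\eta_s\Lambda(\eta_s)n_s\big).
\]
The first term on the right can only decrease $|e_s|$. For the second, \eqref{eq:Imw} gives
\[
\eta_s\Lambda(\eta_s)=\lambda^{1/2}\Lg^4(\eta_s+\lambda^2)\lesssim\eta\Lambda(\eta).
\]
By~\eqref{eq:n}, we conclude that $|e_{\lambda^2}|\lesssim\lambda^{90}+\eta\Lambda(\eta)\Lg$. Dividing by $\eta$,
\[
1-q_{\lambda^2}=\Psi(\xi)+O(\Lambda(\eta)\Lg).
\]
Finally $\eta\,\E Z(\xi_L)=(1-q_{\lambda^2})\Impt\theta_{\lambda^2}$, so~\eqref{eq:local} and Lemma~\ref{lem:conc} complete the proof.
\end{proof}

\subsection{The profile at low frequencies}
\begin{lemma}\label{lem:shape}
Let $z$ satisfy~\eqref{eq:domain} and let $r=r(\eta)$. There is $c_1>0$ such that
\begin{align}
1-\Psi(\xi)&\leq Cr^2|\xi|^2&&\text{for all }\xi,\label{eq:shape1}\\
0\leq\Psi(\xi)&\leq(1+cr^2|\xi|^2)^{-1}&&\text{for }|\xi|\leq c_1(\eta+\lambda^2).\label{eq:shape2}
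\end{align}
\end{lemma}

\begin{proof}
Let $b=\Impt w$. By~\eqref{eq:Imw}, $b\asymp\eta+\lambda^2$ and $N/b^2\asymp r^2$. Lemma~\ref{lem:free} gives $Y_w\lesssim|\xi|^2/b^2$, so~\eqref{eq:shape1} follows from $1-\Psi\leq NY_w$. When $|\xi|/b$ is small, the same lemma gives $c|\xi|^2/b^2\leq Y_w\leq\frac12$. Then $1/\Psi=1+NY_w/(1-Y_w)\geq1+cr^2|\xi|^2$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

The error in Theorem~\ref{thm:profile} is $O(\lambda^\delta\Lg^5)$ in every $L^p$. On the torus the same holds for each $Z_x$, by translation invariance. Minkowski's and Markov's inequalities therefore give the following.
\begin{equation}\label{eq:avg}
\parbox{0.82\textwidth}{The absolute value of this error, averaged over $E$, $\xi$ and $x$ against a deterministic probability measure, is at most $\lambda^{\delta/2}$ with high probability.}
\end{equation}

\subsection{Proof of Theorem~\ref{thm:dyn}}
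By Plancherel's theorem in the time variable,
\begin{equation}\label{eq:abel}
\mathcal P_\eta(x):=2\eta\int_0^\infty e^{-2\eta t}|(e^{-itH})_{0x}|^2\diff t
=\frac\eta\pi\int_\R\big|(H-E-i\eta)^{-1}_{0x}\big|^2\diff E .
\end{equation}
This is a probability distribution on $\Z^d$. We will only need lower bounds on its integrals of nonnegative functions, so the energies outside $I$ can be discarded.

Let $\eps=\delta/200$, and choose $I$ with $\int_I\rho\geq1-\eps$. By Theorem~\ref{thm:local} and Lemma~\ref{lem:free}, there is a constant $\eta_*\in(0,1]$ such that
\begin{equation}\label{eq:mass}
\frac1\pi\int_I\Impt m(w)\diff E\geq1-2\eps\qquad\text{for }\lambda^{5/2-\delta}\leq\eta\leq\eta_* .
\end{equation}
We use the $O(\Lg)$ values $\eta=2^k\lambda^{5/2-\delta}\leq\eta_*$, $k\geq0$. With high probability, the applications of~\eqref{eq:avg} below hold for all of them at once. If $M\geq1$ and $2M/\eta_*\leq T\leq\lambda^{-5/2+\delta}$, then one of these values satisfies
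\begin{equation}\label{eq:choice}
M\leq\eta T\leq2M .
\end{equation}
For that value, $r=r(\eta)$ is comparable to $\ell_T$, with constants depending on $M$.

\emph{The tail bound.} Let $\mathsf g$ be the centered Gaussian measure on $\R^d$ with covariance $(C_1r)^{-2}$ times the identity. By~\eqref{eq:abel}, \eqref{eq:avg}, \eqref{eq:shape1} and~\eqref{eq:mass},
\begin{align*}
\sum_xe^{-|x|^2/(2C_1^2r^2)}\mathcal P_\eta(x)
&\geq\frac1\pi\int_I\int\eta Z(\xi)\diff\mathsf g(\xi)\diff E\\
&\geq1-2\eps-CC_1^{-2}-C\lambda^{\delta/2}\geq1-4\eps,
\end{align*}
once $C_1$ is a large enough constant. Hence
\[
\sum_{|x|\geq C_1r}\mathcal P_\eta(x)\leq\frac{4\eps}{1-e^{-1/2}}\leq11\eps .
\]
Choose $\eta$ by~\eqref{eq:choice} with $M=1$. Then $2\eta Te^{-2\eta T}\geq\frac1{14}$, so $\mu_T\leq14\mathcal P_\eta$. This proves~\eqref{eq:tail}.

\emph{The lower bound.} Fix $\xi$ with $|\xi|=c_1/r$. Since $1/r\leq\eta+\lambda^2$, \eqref{eq:shape2} gives $1-\Psi(\xi)\geq c$. By~\eqref{eq:abel}, \eqref{eq:avg} and~\eqref{eq:mass}, there is a constant $c_2>0$ with
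\[
\sum_x(1-\cos\xi\cdot x)\mathcal P_\eta(x)\geq\frac1\pi\int_I\eta\Rept\big(Z(0)-Z(\xi)\big)\diff E\geq c_2 .
\]
Fix $M\geq1$ with $2e^{-2M}\leq c_2/2$, and choose $\eta$ by~\eqref{eq:choice}. Split the time integral in~\eqref{eq:abel} at $T$. Bound $1-\cos\xi\cdot x$ by $\frac12|\xi|^2|x|^2$ for $t\leq T$, and by $2$ for $t>T$. This gives
\[
c_2\leq2Mc_1^2r^{-2}\sum_x|x|^2\mu_T(x)+2e^{-2M},
\]
which proves~\eqref{eq:lower}.\qed

\subsection{Proof of Theorem~\ref{thm:scaling}}
Take $I=\{E\}$, $\delta<\min\{\frac14,\frac12-\kappa\}$ and $\eta=\lambda^{2+\kappa}$. Constants may now depend on $f$. Put $\tau=\lambda^{-2}\ell^{-2}\eta^{-1}=\lambda^{\kappa'-\kappa}$, so that $\tau\to\infty$ and $\tau\asymp r^2/\ell^2$. By Fourier inversion, the quantity in the theorem is
\[
S(\lambda)=(2\pi)^{-d}\int_{\R^d}\hat f(k)\,\tau\eta Z(k/\ell)\diff k .
\]
Let $\bar S(\lambda)$ be the same integral with $\eta Z$ replaced by $\Impt m(w)\Psi$. By Theorem~\ref{thm:profile},
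\begin{equation}\label{eq:S}
\|S(\lambda)-\bar S(\lambda)\|_{L^p}\lesssim\lambda^{1/2-2\kappa+\kappa'}\Lg^5,
\end{equation}
and the exponent of $\lambda$ is positive.

As $\lambda\to0$, Theorem~\ref{thm:local} and Lemma~\ref{lem:free} give $w\to E$ and $\lambda^{-2}\Impt w\to\pi\rho(E)$. In particular $\ell\Impt w\to\infty$. For fixed $k\neq0$, Lemma~\ref{lem:free} then shows that $Y_w(k/\ell)\to0$ and
\[
\frac{NY_w(k/\ell)}{\tau}\to\frac{\nu(E)|k|^2}{4d\pi\rho(E)^2},
\qquad\text{so}\qquad
\tau\Impt m(w)\Psi(k/\ell)\to\frac{\beta_E}{|k|^2}.
\]
For $|k|\leq c_1\lambda^{-\kappa'/2}$, \eqref{eq:shape2} gives $0\leq\tau\Psi(k/\ell)\lesssim|k|^{-2}$. The remaining $k$ contribute $o(1)$, because $|\Psi|\leq1$ and $\hat f$ decays rapidly. The function $|k|^{-2}\hat f(k)$ is integrable; for $d=2$ this uses $\hat f(0)=0$. By dominated convergence,
\[
\bar S(\lambda)\to\beta_E(2\pi)^{-d}\int\hat f(k)|k|^{-2}\diff k=\beta_E\int f\,\Gamma .
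\]
By~\eqref{eq:S} with $p$ large and the Borel--Cantelli lemma, $S$ converges almost surely to this limit along $\lambda_n=n^{-1/10}$.

It remains to fill the gaps in this sequence. Let $u_\lambda=(H-z)^{-1}\delta_0$, where $z=E+i\lambda^{2+\kappa}$. The equation $\lambda Vu_\lambda=\delta_0+(z-\Delta)u_\lambda$ gives $\|Vu_\lambda\|_2\lesssim\lambda^{-1}\eta^{-1}$. For $\lambda/2\leq\lambda'\leq\lambda$, the resolvent identity then gives $\|u_\lambda-u_{\lambda'}\|_2\lesssim\lambda^{-1}\eta^{-2}|\lambda-\lambda'|$. The weight $\lambda^{-2}\ell^{-2}f(x/\ell)$ is bounded and Lipschitz in $\lambda$, uniformly in $x$. Hence $|S(\lambda)-S(\lambda')|\lesssim\lambda^{-9}|\lambda-\lambda'|$ for every realization of $V$. Since $\lambda_n-\lambda_{n+1}\lesssim\lambda_n^{11}$, the theorem follows.\qed

\subsection{Proof of Theorem~\ref{thm:deloc}}
As in~\cite[Proposition 7.1]{EKYY13} and~\cite{BDH25b}, the point is that localized eigenfunctions would put too much of the resolvent near the diagonal. We detect this by averaging over modulations.

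Let $\eta=\lambda^{5/2-\delta}$ and $\varrho=\lambda^{-9/4+\delta}$, so that $r=r(\eta)\asymp\lambda^{-\delta/2}\varrho$. Choose $\xi\in\frac{2\pi}L\Z^d$ with $1\leq r|\xi|\leq2$, and let $n=\lfloor r/(20\varrho)\rfloor$. Then $n\asymp\lambda^{-\delta/2}$ and $n|\xi|\leq1/(10\varrho)\leq c_1\lambda^2$. For $E\in I$ and $R=(H_L-E-i\eta)^{-1}$, put
\[
\tilde R:=\frac1n\sum_{j=1}^nU^jRU^{-j}.
\]
By~\eqref{eq:avg} and~\eqref{eq:shape2}, with high probability its Hilbert--Schmidt norm satisfies
\begin{align*}
\|\tilde R\|_{\rm HS}^2&=\frac1{n^2}\sum_{j,k=1}^n\sum_xZ_x((j-k)\xi)\\
&\lesssim\frac{L^d}\eta\Big(\frac1{n^2}\sum_{j,k=1}^n\frac1{1+c(j-k)^2}+\lambda^{\delta/2}\Big)\lesssim\frac{L^d\lambda^{\delta/2}}{\eta}.
\end{align*}

Let $\psi$ be a $\varrho$-localized eigenfunction with eigenvalue in $[E-\eta,E+\eta]$. On the ball where it is localized, $e^{ij\xi\cdot x}$ stays within $\frac1{10}$ of its value at the center, for every $j\leq n$. Hence $|\langle\psi,U^j\psi\rangle|\geq\frac12$. Also, the operator $\Impt R=(R-R^*)/2i$ is at least $(2\eta)^{-1}$ times the projection onto $\psi$. Therefore
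\[
\Impt\langle\psi,\tilde R\psi\rangle\geq\frac1{2\eta n}\sum_{j=1}^n|\langle\psi,U^j\psi\rangle|^2\geq\frac1{8\eta}.
\]
An orthonormal basis thus contains at most $64\eta^2\|\tilde R\|_{\rm HS}^2\lesssim\eta L^d\lambda^{\delta/2}$ such vectors. Covering $I$ by $O(\eta^{-1})$ windows, we find $O(L^d\lambda^{\delta/2})$ localized eigenfunctions with eigenvalue in $I$, with high probability.

Finally, $\lambda\max_{x\in\Z^d_L}|V_x|\leq|I|/4$ with high probability. By Weyl's inequality, $H_L$ then has at least as many eigenvalues in $I$ as $\Delta_L$ has in the middle half of $I$. That number is at least $cL^d$, because $\rho>0$ on $I$.\qed

\appendix
\section{Moments of the free resolvent}

\begin{lemma}\label{lem:free}
Let $w=a+ib$ with $a\in I'$ and $0<b\leq2$. Then $\Impt m(w)\asymp1$, and there is $\sigma(w)\asymp1$ such that
\begin{equation}\label{eq:Y}
0\leq\sigma(w)\frac{|\xi|^2}{b^2}-Y_w(\xi)\lesssim\frac{|\xi|^4}{b^4}\qquad\text{for all }\xi\in\R^d .
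\end{equation}
As $b\to0$, uniformly in $a\in I'$,
\[
\Impt m(w)\to\pi\rho(a),\qquad\sigma(w)\to\frac{\nu(a)}{4d\rho(a)}.
\]
\end{lemma}

\begin{proof}
Define $\sigma(w)=\frac{b^2}{2d}\sum_x|x|^2K_w(x)$. The Fourier transform of $(\Delta-w)^{-1}\delta_0$ is $(\omega-w)^{-1}$, so Plancherel's theorem gives
\[
\Impt m(w)=\int\frac{b}{|t-w|^2}\,\rho(t)\diff t,\qquad
2d\,\sigma(w)\Impt m(w)=\int\frac{b^3}{|t-w|^4}\,\nu(t)\diff t .
\]
The two kernels have integrals $\pi$ and $\pi/2$. As $b\to0$ they concentrate at $t=a$ and tend to zero uniformly away from it. The functions $\rho$ and $\nu$ are integrable, and they are continuous and positive near $I'$. So both integrals extend to positive continuous functions of $(a,b)\in I'\times[0,2]$, equal to $\pi\rho(a)$ and $\frac\pi2\nu(a)$ at $b=0$. This proves all the claims except~\eqref{eq:Y}.

Since $|\omega-w|\geq b$ and $b\leq2$, we have $|\partial_j^2(\omega-w)^{-1}|\lesssim b^{-2}|\omega-w|^{-1}$. By Plancherel again, $\sum_x|x|^4K_w(x)\lesssim b^{-4}$. The kernel $K_w$ is invariant under permutations and reflections of the coordinates, so $\frac12\sum_x(\xi\cdot x)^2K_w(x)=\sigma(w)|\xi|^2/b^2$. Now~\eqref{eq:Y} follows from $0\leq\frac12t^2-(1-\cos t)\leq\frac1{24}t^4$.
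\end{proof}

\end{document}
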